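\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Knap}{\textsc{Knapsack}}
\newcommand{\Rel}{\textsc{Relocation}}

\title{Approximating Nash Social Welfare Is a Single-Agent Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Constant-factor approximations for Nash social welfare (NSW) have so far been found one valuation class at a time. We characterize the approximability of the problem, up to an absolute constant factor, for all classes at once. For every class of subadditive valuations, symmetric NSW is as approximable as utilitarian welfare, and both are as approximable as maximizing a single valuation under a knapsack constraint. For every class of XOS valuations with a clause oracle, NSW with arbitrary weights (and with unit-demand agents allowed) is as approximable as maximizing a single valuation under a budget on the cost of rerouting a bipartite matching.

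The second result gives a constant-factor approximation for arbitrary weights and XOS valuations given by their clauses. The best previous ratio was $O(\sqrt n)$, and the configuration LP has integrality gap $\Omega(\sqrt n)$ in this setting. It also gives an $O(k)$-approximation for submodular valuations under $k$-system constraints. In the other direction, it gives an explicit class for which the symmetric problem has a constant-factor approximation and the asymmetric problem is hard to approximate within $\log^{1-\varepsilon}m$.
\end{abstract}

\tableofcontents

\section{Introduction}

An instance of the Nash social welfare problem has a set $\G$ of $m$ indivisible items and a set $\A$ of $n$ agents. Agent $i$ has a valuation $v_i:2^\G\to\R_+$ and a weight $w_i>0$. One looks for disjoint bundles $(S_i)_{i\in\A}$ that maximize
\[
\Big(\prod_{i\in\A}v_i(S_i)^{w_i}\Big)^{1/\sum_i w_i}.
\]
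The problem is \emph{symmetric} if the weights are equal, and \emph{asymmetric}, or weighted, in general. It is the standard compromise between utilitarian welfare $\sum_i v_i(S_i)$, which ignores fairness, and max-min welfare, which ignores efficiency.

\paragraph{Computational complexity}
Cole and Gkatzelis \cite{CG} found the first constant-factor approximation, for symmetric additive instances. Garg, Husi\'c and V\'egh \cite{GHV} reached Rado valuations, with a ratio that depends on the spread of the weights. They asked which larger classes admit a constant factor, and whether the dependence on the weights can be removed.

In the symmetric case, constant factors followed for submodular valuations \cite{LV,GHLVV} and for subadditive valuations with demand queries \cite{DLRV}. In the asymmetric case they followed for additive \cite{FL} and submodular valuations \cite{FHLZ,BFHLZ}, by rounding the configuration LP. That method goes no further. Chen, Feng, Hu, Li and Zhang \cite{CFHLZ} recently gave an $O(\sqrt n)$-approximation for asymmetric subadditive instances with demand queries. They also showed that the LP has gap $\Omega(\sqrt n)$ for XOS valuations with few clauses, and that demand queries cannot give a ratio better than $\Omega(\sqrt{n/\log n})$.

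These results leave the general question open. Given a class of valuations and a way to access them, how well can NSW be approximated?

\paragraph{Our contributions}
We answer this question up to an absolute constant factor. In both the symmetric and the asymmetric case, the answer is the approximability of a problem that involves one valuation $v$ and no fairness objective.

In $\Knap$, we maximize $v(T)$ subject to a bound on the total price of $T$. In $\Rel$, some items are occupied by tenants, who can be moved to other items at given costs. We maximize $v(T)$ subject to a bound on the cost of vacating $T$. Knapsack constraints and partition matroid constraints are both special cases. An algorithm for $\Rel$ is \emph{certified} if it proves the value of its solution by an additive lower bound on $v$. For XOS valuations with a clause oracle, every algorithm can be made certified. Section~\ref{sec:prelim} has the formal definitions.

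\begin{theorem}[Main]\label{thm:main}
Let $\C$ be a class of subadditive valuations.
\begin{enumerate}[label=(\roman*)]
\item A certified $\alpha$-approximation for $\Rel(\C)$ yields a $2^{15}\alpha$-approximation for asymmetric NSW in which every valuation is in $\C$ or is unit-demand. The reduction is deterministic and otherwise uses only the values of single items.
\item Given value oracles, an $\alpha$-approximation for asymmetric NSW with one valuation from $\C$ and all others unit-demand yields a $16\alpha$-approximation for $\Rel(\C)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sym}
Let $\C$ be a class of subadditive valuations with value oracles. If one of the following problems has an $\alpha$-approximation, then all three have $O(\alpha)$-approximations:
symmetric NSW over $\C$, utilitarian welfare over $\C$, and $\Knap(\C)$.
\end{theorem}

With equal weights, then, the Nash objective is computationally no harder and no easier than the utilitarian one. With unequal weights, the additional difficulty for an XOS class is exactly the difference between a knapsack and a relocation constraint. We give one application in each direction.

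\begin{corollary}\label{cor:alg}
Suppose $v_i(S)=\max\{f_i(T):T\subseteq S,\ T\in\I_i\}$, where $f_i$ is monotone submodular and $\I_i$ is a $k$-system, both given by oracles. Then asymmetric NSW has a deterministic $O(k)$-approximation. The same holds if each $v_i$ is the maximum of an explicit list of such functions. In particular, asymmetric NSW has a constant-factor approximation for XOS valuations given by their clauses.
\end{corollary}

This covers, for example, submodular agents whose bundles must be independent in several matroids or must form matchings in a graph. The dependence on $k$ is optimal up to a logarithmic factor, since the case $n=1$ contains $k$-dimensional matching \cite{HSS}.

\begin{corollary}\label{cor:hard}
There is an explicitly described class of XOS valuations, the \emph{subtree valuations}, with the following properties. Value, demand and clause queries can be answered in polynomial time, and symmetric NSW has a constant-factor approximation. For every $\varepsilon>0$, asymmetric NSW has no $\log^{1-\varepsilon}m$-approximation unless NP has randomized quasi-polynomial time algorithms.
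\end{corollary}

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
\textbf{Valuations}&\textbf{Symmetric}&\textbf{Asymmetric}\\\hline\hline
Any subadditive class&$\Theta(\text{ratio of }\Knap)$&\\\hline
Any XOS class&$\Theta(\text{ratio of }\Knap)$&$\Theta(\text{ratio of }\Rel)$\\\hline
XOS, given by clauses&$O(1)$ \cite{DLRV}&$O(1)$, previously $O(\sqrt n)$ \cite{CFHLZ}\\\hline
Submodular over a $k$-system&$O(k)$&$O(k)$\\\hline
Subtree valuations&$O(1)$ \cite{DLRV}&no $\log^{1-\varepsilon}m$\\\hline
\end{tabular}
\caption{Approximability of NSW. Entries without a reference are proved in this paper.}
\end{table}

Our constants are large. They do not improve the ratios known for additive or unconstrained submodular valuations, and we do not determine the optimal constants there.

\subsection{Main ideas}

The proof of Theorem~\ref{thm:main}(i) cannot compare its solution with the configuration LP, because of the gap in \cite{CFHLZ}. The reason for that gap is simple. An agent of tiny weight who needs one of a few items acts as a hard constraint. Many such agents together impose a matroid constraint on a heavy agent, and item prices do not capture this constraint.

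We therefore keep the matching problem itself as the pricing mechanism. As in \cite{GHV}, we consider the best way of giving each agent one item. An agent who wants a whole bundle pays for the damage that its removal does to this matching. This payment is a relocation cost.

Phase~I is an ascending auction for bundles. An agent buys the best bundle she can afford, and defends its items with bids proportional to their additive values. Later buyers can take items from her. When only a quarter of her bids is left, she buys a new bundle. Her old bids stay in the market. As a result, costs never decrease, so what she could not afford at her last purchase she cannot afford at the end. A charging argument shows that the abandoned bids have constant total size.

One auction is not enough. An agent who owns a good bundle no longer needs her matched item. That item becomes cheap, which may allow other agents to buy bundles, and so on. Phase~II repeats the auction, each time entering the bundles found so far as outside options in the matching problem. The error after a round is only logarithmic in the error before it, so it quickly drops to a constant. Phase~III merges the rounds by one more matching computation.

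The new part of Theorem~\ref{thm:sym} that makes it an equivalence is the reduction from $\Knap$ to the two allocation problems. We create many copies of the agent and embed them at random in a common pool of items. The supply of the pool is chosen so that the average agent cannot exceed the budget.

\subsection{Further related work}

\paragraph{Nash social welfare}
For additive valuations, the ratio $e^{1/e}+\varepsilon$ of \cite{BKV,FL} was recently improved in the symmetric case \cite{Vis}. For submodular valuations, \cite{BFHLZ} gives $3.56+\varepsilon$, and \cite{GKK} shows hardness $e/(e-1)$. Cardinality constraints on the bundles are studied in \cite{GSVVY}.

\paragraph{Reductions}
The closest earlier work is by Dobzinski, Li, Rubinstein and Vondr\'ak \cite{DLRV}. They reduce symmetric NSW to two subroutines, a solver for the configuration LP and a rounding procedure for it. Our reduction from symmetric NSW to $\Knap$ follows their template, including their iterated rounding with random colors. Knapsack algorithms were used to solve the configuration LP in \cite{FHLZ}. To our knowledge, the converse reductions and the asymmetric characterization are new.

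\paragraph{Techniques}
Light unit-demand agents are used as blockers in the lower bounds of \cite{BFHLZ,CFHLZ}. The auction borrows from ascending auctions \cite{KC}, from supporting prices for XOS valuations \cite{DNS}, and from the geometric charging used for preemptive streaming algorithms \cite{CK}. Phase~III uses the bucketing of Shmoys and Tardos \cite{ST}.

\paragraph{Organization of the paper}
Section~\ref{sec:prelim} defines the single-agent problems and collects facts about matchings. Section~\ref{sec:overview} describes the three phases and derives Theorem~\ref{thm:main}(i). Sections~\ref{sec:p1}--\ref{sec:p3} analyze the phases. Section~\ref{sec:rel} proves Theorem~\ref{thm:main}(ii) and the two corollaries. Section~\ref{sec:sym} proves Theorem~\ref{thm:sym}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base 2, and $\log^+x=\max\{0,\log x\}$. For a vector $a$ we write $a(X)=\sum_{j\in X}a_j$. For a set function $f$ we write $f(j\mid X)=f(X+j)-f(X)$. We abbreviate $v_i(\{j\})$ to $v_{ij}$. All input numbers are rational.

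\subsection{Valuation functions}

A \emph{valuation} is a monotone set function $v$ with $v(\emptyset)=0$. All valuations in this paper are \emph{subadditive}, that is, $v(X\cup Y)\le v(X)+v(Y)$. A valuation is \emph{XOS} if it is a maximum of nonnegative additive functions, called clauses. A \emph{clause oracle} returns, for a given set, a clause that attains its value. A valuation is \emph{unit-demand} if $v(X)=\max_{j\in X}v(\{j\})$.

A \emph{class} $\C$ is a set of valuations, each on its own ground set, together with a way of accessing them by descriptions or oracles. We assume that $\C$ is closed under renaming items, deleting items, and adding items that contribute no value.

An \emph{$\alpha$-approximation} is a polynomial-time algorithm that always returns a feasible solution, and with probability at least $1/2$ returns one of value at least $1/\alpha$ times the optimum. When we use one as a subroutine, we repeat it and keep the best answer, so we may assume that every call succeeds. We treat $\alpha$ as a number valid for the whole class. All our reductions have polynomial size, so they also apply to ratios that grow with the instance.

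\subsection{The single-agent problems}

\begin{definition}
An instance of $\Knap(\C)$ consists of $v\in\C$, prices $p\ge0$ and a budget $B>0$. The goal is to maximize $v(T)$ subject to $p(T)\le B$.
\end{definition}

\begin{definition}
Consider a finite set of \emph{tenants} and a cost $\ell_{kj}\in[0,\infty]$ for placing tenant $k$ on item $j$. Each tenant has a \emph{home} item where her cost is zero, and the homes are distinct. The \emph{relocation cost} $c(T)$ is the minimum cost of matching all tenants to items outside $T$.

An instance of $\Rel(\C)$ consists of $v\in\C$, a relocation cost $c$ given by the numbers $\ell_{kj}$, and a budget $B>0$. The goal is to maximize $v(T)$ over the \emph{affordable} sets $T$, those with $c(T)\le B$.
\end{definition}

A \emph{certified} $\alpha$-approximation returns an affordable set $T$ and a vector $a\in\R_+^T$ with $a(X)\le v(X)$ for all $X\subseteq T$. Its guarantee is that $a(T)$ is at least $1/\alpha$ times the optimum. For unit-demand valuations, the best affordable single item is a certified optimum.

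\subsection{Matchings and simple bounds}

Consider a bipartite graph between tenants and items with real edge weights. For a set $\K$ of tenants, let $W(\K)$ be the maximum weight of a matching whose set of covered tenants is $\K$. Put $W(\K)=-\infty$ if there is no such matching. The following facts are classical \cite{Sha,Mur}.

\begin{lemma}\label{lem:exchange}
\begin{enumerate}[label=(\alph*)]
\item If $\K\subseteq\K'$ and $X\cap\K'=\emptyset$, then $W(\K)+W(\K'\cup X)\le W(\K\cup X)+W(\K')$.
\item For any $\K,\K'$ and $x\in\K\setminus\K'$, there is $Y\subseteq\K'\setminus\K$ with $|Y|\le1$ such that
\[W(\K)+W(\K')\le W((\K-x)\cup Y)+W((\K'+x)\setminus Y).\]
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the left-hand sides are finite. For (b), take optimal matchings for $\K$ and $\K'$. In their symmetric difference, $x$ is an end of an alternating path. The other end is an item or a tenant of $\K'\setminus\K$. Exchange the two matchings along this path. For (a), take optimal matchings for $\K'\cup X$ and $\K$. Now the paths starting in $X$ all end in items, so they are disjoint. Exchange along all of them.
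\end{proof}

A \emph{blocker} of item $j$ is a tenant whose only edge goes to $j$ and has weight zero. Let $W(\K;T)$ be the value of $W$ on $\K$ together with one blocker for each item of $T$. This is the best weight of a matching for $\K$ that avoids $T$. If $W(\K)$ is finite, define
\[
c_\K(T)=W(\K)-W(\K;T)\in[0,\infty].
\]
Every relocation cost has this form, with edge weights $-\ell_{kj}$. The function $c_\K$ is monotone. By Lemma~\ref{lem:exchange}(a) it is supermodular, and in particular $c_\K(X\cup Y)\ge c_\K(X)+c_\K(Y)$ for disjoint $X,Y$. The same lemma gives
\begin{equation}\label{eq:mono}
c_\K(T)\le c_{\K'}(T)\qquad\text{if }\K\subseteq\K'\text{ and }W(\K')>-\infty.
\end{equation}

\begin{lemma}\label{lem:isrel}
The function $c_\K$ can be written as a relocation cost in polynomial time, using auxiliary items.
\end{lemma}
\begin{proof}
Let $\omega$ denote the edge weights and let $\mu$ be an optimal matching for $\K$. By LP duality there are $u_k$ and $\pi_j\ge0$ such that $\ell_{kj}:=u_k+\pi_j-\omega_{kj}$ is nonnegative on all edges and zero on $\mu$, and such that $\pi$ vanishes on the items that $\mu$ does not cover. Every matching $\mu'$ for $\K$ satisfies
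\[
W(\K)-\omega(\mu')=\ell(\mu')+\pi(\text{items not covered by }\mu').
\]
Let $c^\circ(T)$ be the minimum of $\ell(\mu')$ over matchings $\mu'$ that avoid $T$. The identity gives $c_\K(T)\ge c^\circ(T)+\pi(T)$. In a minimizer $\mu'$, we may revert to $\mu$ on every component of $\mu\triangle\mu'$ that does not meet $T$. After this, all items covered by $\mu$ and not by $\mu'$ lie in $T$. Hence $c_\K(T)=c^\circ(T)+\pi(T)$.

Finally, place the tenants of $\K$ on new copies $j'$ of the items, with costs $\ell$ and homes given by $\mu$. For each item $j$, add a tenant with home $j$ who can move only to $j'$, at cost $\pi_j$. The resulting relocation cost is $c^\circ(T)+\pi(T)$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $c$ be a relocation cost or a nonnegative additive function, and let $B>0$. A set $X$ can be partitioned into at most $2c(X)/B+1$ pieces, each of which is a single item or has cost at most $B$.
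\end{lemma}
\begin{proof}
Scan the items, and open a new piece whenever adding the next item to the current piece would give a cost above $B$. The union of two consecutive pieces costs more than $B$. If there are $s$ pieces, superadditivity gives $\lfloor s/2\rfloor B\le c(X)$.
\end{proof}

\section{Overview of the approach}\label{sec:overview}

In Sections~\ref{sec:overview}--\ref{sec:p3} we prove Theorem~\ref{thm:main}(i). We normalize $\sum_iw_i=1$ and assume $\opt>0$. For the analysis, fix an optimal allocation $(O_i)$. Let $o_i$ be a most valuable single item of $O_i$, and put
\[
\lambda_i=v_{io_i}>0,\qquad Q_i=O_i-o_i,\qquad Q=\bigcup_iQ_i.
\]

A \emph{market} is a weighted bipartite graph in which the agents are the tenants. Agent $i$ has an edge of weight $w_i\lfloor\log v_{ij}\rfloor$ to every item $j$ with $v_{ij}>0$. She may also have \emph{outside options}. An outside option of level $g>0$ is an extra item, adjacent only to her, with weight $w_i\lfloor\log g\rfloor$. The \emph{value} of the market is $W(\A)$, and its \emph{cost function} is $c=c_\A$. Both $W(\A)$ and $c(Q)$ are finite, since each agent $i$ can be matched to $o_i$.

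\subsection{Phase I: The auction}

Given a market, the auction finds bundles that are cheap to remove from it and that consist of many small items. An agent may end up with no bundle. The guarantee is that, on average, an agent's optimal bundle is not much better than either her new bundle or the single item $o_i$.

\begin{lemma}\label{lem:auction}
Given a market and a number $K\ge1$, we can compute in polynomial time disjoint sets $B_i\subseteq\G$, vectors $a_i\in\R_+^{B_i}$ with $a_i(X)\le v_i(X)$ for all $X\subseteq B_i$, and numbers $y_i\ge0$, such that
\begin{enumerate}[label=(\roman*)]
\item $a_i(B_i)\ge y_i/4$, and $a_{ij}\le y_i/K$ for all $j\in B_i$;
\item $c(\bigcup_iB_i)\le4$;
\item $\displaystyle\sum_iw_i\log^+\frac{v_i(O_i)}{\alpha\max\{y_i,K\lambda_i\}}\le\log\big(18+2c(Q)\big)$.
\end{enumerate}
\end{lemma}

\subsection{Phase II: Turning bundles into outside options}

Let $L=\max\{1,\lceil\log m\rceil\}$. For $t=1,\dots,L$ let
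\[
\gamma_t=2^{t-L-1},\qquad K_t=8/\gamma_t.
\]
Let $\M_0$ be the market with no outside options. In round $t$, we run the auction in $\M_{t-1}$ with parameter $K_t$ and obtain $B_{it}$, $a_{it}$ and $y_{it}$. Put $g_{it}=y_{it}/K_t$. The market $\M_t$ arises from $\M_{t-1}$ by giving each agent $i$ with $g_{it}>0$ a new outside option of level $g_{it}$. Let $M_t$ be the value of $\M_t$ and $c_t$ its cost function.

\begin{lemma}\label{lem:boot}
$M_L\ge\log(\opt/\alpha)-11$.
\end{lemma}

\subsection{Phase III: Realizing the outside options}

The bundles of different rounds can overlap each other and the optimal matching of $\M_L$. We give round $t$ a $\gamma_t$ share of the items. The levels $g_{it}$ were chosen so that this share suffices.

\begin{lemma}\label{lem:round}
We can compute in polynomial time an allocation $(S_i)$ with $\sum_iw_i\log v_i(S_i)\ge M_L-4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
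By Lemmas~\ref{lem:boot} and~\ref{lem:round}, the allocation has NSW at least $\opt/(2^{15}\alpha)$.
\end{proof}

\section{Phase I: The auction}\label{sec:p1}

Agent $i$ has budget $b_i=w_i+1/n$, so $\sum_ib_i=2$. A \emph{bid} of size $p$ on item $j$ is a new tenant with two edges: one of weight $p$ to $j$, and one of weight zero to a private item of its own. The auction maintains a set $Z$ of bids, initially empty. We write
\[
d(T)=c_{\A\cup Z}(T),\qquad \Phi=W(\A\cup Z)-W(\A).
\]
By Lemma~\ref{lem:isrel}, $d$ is a valid cost function for the $\Rel$ algorithm.

\paragraph{Algorithm} A \emph{turn} of agent $i$ has three steps.
\begin{enumerate}
\item For each positive $\lambda\in\{v_{ij}:j\in\G\}$, run the certified algorithm with cost $d$ and budget $b_i$ on $v_i$ restricted to the items with $v_{ij}\le\lambda$. Call its answer $(T,a)$ \emph{fine} if $a(T)\ge K\lambda$.
\item If no answer is fine, agent $i$ \emph{retires} with $y_i=0$. Otherwise, take a fine answer $(T,a)$ with the largest $a(T)$ and set $y_i=a(T)$. For each $j\in T$, add to $Z$ a bid of size $2b_ia_j/y_i$ on $j$. We call this a \emph{bidding turn}. Its bids have total size $2b_i$.
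\item Compute an optimal matching for $\A\cup Z$, and delete from $Z$ every bid that is matched to its private item.
\end{enumerate}
Every agent takes one turn at the start. After that, an agent who has not retired takes a new turn whenever the surviving bids of her latest turn have total size less than $b_i/2$. Those bids remain in $Z$, and we call them \emph{abandoned}.

When no turn is due, we stop. For an agent who has not retired, $B_i$ is the set of items carrying the surviving bids of her latest turn, and $a_i$ is the certificate of that turn restricted to $B_i$. For a retired agent, $B_i=\emptyset$.

\begin{proof}[Proof of Lemma~\ref{lem:auction}]
\emph{Costs never decrease.} Adding bids does not decrease $d(T)$, by \eqref{eq:mono}. The deletion in Step~3 leaves $W(\A\cup Z)$ unchanged. It cannot increase $W(\A\cup Z;T)$, because the deleted bids could have used their private items. So it does not decrease $d(T)$ either.

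\medskip
\emph{The total size of the bids.} A bidding turn of agent $i$ increases $\Phi$ by at least $b_i$. Indeed, the old tenants can vacate $T$ at a loss of $d(T)\le b_i$, and the new bids then gain $2b_i$. Let $\beta$ be the sum of $b_i$ over all bidding turns so far. Then $\Phi\ge\beta$.

After a turn, let $P$ be the total size of the bids in $Z$, and let $R$ be the set of items they occupy in the optimal matching. The agents' part of this matching avoids $R$ and has weight $W(\A)+\Phi-P$. Hence
\[
0\le c(R)\le P-\Phi.
\]
The bids that are not abandoned have total size at most $\sum_i2b_i=4$. The abandoned bids from one turn of agent $i$ have total size less than $b_i/2$. Therefore
\[
\beta\le\Phi\le P\le4+\beta/2.
\]
It follows that $\beta\le8$, $\Phi\le8$ and $c(R)\le4$. Since $b_i\ge1/n$, there are at most $8n$ bidding turns and at most $n$ other turns. So the auction runs in polynomial time.

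The surviving bids occupy distinct items, so the sets $B_i$ are disjoint subsets of $R$. This proves (ii). For an agent who has not retired, the stopping rule gives $2b_ia_i(B_i)/y_i\ge b_i/2$. Her answer was fine, so $a_{ij}\le v_{ij}\le\lambda\le y_i/K$. This proves (i).

\medskip
\emph{Comparison with the optimum.} Let $d$ now denote the final cost function. Superadditivity and $W(\A\cup Z;Q)\ge W(\A;Q)$ give
\begin{equation}\label{eq:sumd}
\sum_id(Q_i)\le d(Q)\le W(\A)+\Phi-W(\A;Q)\le8+c(Q).
\end{equation}
By Lemma~\ref{lem:split}, $Q_i$ splits into $s_i\le2d(Q_i)/b_i+1$ pieces, each a single item or of final cost at most $b_i$. A single item has value at most $\lambda_i$.

Since costs never decrease, each other piece was affordable in the last turn of agent $i$. All its items have value at most $\lambda_i$, so it was a feasible solution in the call with $\lambda=\lambda_i$. The answer to that call had $a(T)\le y_i$ if it was fine, and $a(T)<K\lambda_i$ otherwise. So the piece has value at most $\alpha\max\{y_i,K\lambda_i\}$. Adding $o_i$ and using subadditivity,
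\[
v_i(O_i)\le(s_i+1)\,\alpha\max\{y_i,K\lambda_i\}.
\]
By \eqref{eq:sumd} and $w_i\le b_i$, we have $\sum_iw_i(s_i+1)\le18+2c(Q)$. Concavity of the logarithm now gives (iii).
\end{proof}

\section{Phase II: Turning bundles into outside options}\label{sec:p2}

The values $M_t$ are nondecreasing in $t$. The market $\M_{t-1}$ is $\M_t$ with blockers on the new outside options. Thus \eqref{eq:mono} gives
\begin{equation}\label{eq:cdown}
c_t(T)\le c_{t-1}(T)\qquad\text{for all }T\subseteq\G.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:boot}]
Let $G_{it}=\max_{s\le t}g_{is}$, with $G_{i0}=0$. Define the \emph{deficit} after round $t$ as
\[
D_t=\sum_iw_i\log^+\frac{v_i(O_i)}{\alpha\max\{G_{it},\lambda_i\}}.
\]
In $\M_t$, match every agent $i$ to the better of $o_i$ and her best outside option. This matching avoids $Q$. Rounding the logarithms down loses at most 1 in total, so
\begin{equation}\label{eq:deficit}
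M_t-c_t(Q)\ge\log(\opt/\alpha)-1-D_t.
\end{equation}
If $M_L\ge\log(\opt/\alpha)-1$, we are done. Otherwise $M_t<\log(\opt/\alpha)-1$ for all $t$, and \eqref{eq:deficit} gives $c_t(Q)\le D_t$ for all $t$.

We have $\max\{y_{it},K_t\lambda_i\}\le K_t\max\{G_{it},\lambda_i\}$ and $\log K_t=4+L-t$. Lemma~\ref{lem:auction}(iii) therefore implies
\[
D_t\le4+(L-t)+\log(18+2D_{t-1}).
\]
We claim that $D_t\le10+2(L-t)$. For $t=0$, subadditivity gives $v_i(O_i)\le m\lambda_i$, so $D_0\le\log m\le L$. For the induction step put $u=L-t$. Then
\[
D_t\le4+u+\log(42+4u)\le4+u+(6+u).
\]
Hence $D_L\le10$, and \eqref{eq:deficit} completes the proof.
\end{proof}

\section{Phase III: Realizing the outside options}\label{sec:p3}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Sort each $B_{it}$ by nonincreasing value of $a_{it}$ and cut it into consecutive blocks of $1/\gamma_t$ items. Discard the last block if it is incomplete. Add each block to $\M_L$ as a new tenant, with edges of weight zero to its own items. We compute a maximum weight matching that covers all agents and all blocks.

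To see that it exists and has large weight, we construct a fractional matching. Let $B^t=\bigcup_iB_{it}$. By Lemma~\ref{lem:auction}(ii) and \eqref{eq:cdown}, the market $\M_L$ has a matching $\mu_t$ of the agents that avoids $B^t$ and has weight at least $M_L-4$. Let $\mu_0$ be an optimal matching of $\M_L$. Match the agents according to
\[
2^{-L}\mu_0+\sum_{t=1}^L\gamma_t\mu_t,
\]
which is a convex combination. Give each block of round $t$ a $\gamma_t$ fraction of each of its items. Every agent and every block is fully covered. Round $t$ uses each item to extent at most $\gamma_t$, since $\mu_t$ avoids $B^t$ and the sets $B_{it}$ are disjoint. So no item is overused. By integrality of the bipartite matching polytope, the computed matching has weight at least $M_L-4$.

Let $S_i$ consist of the items of $\G$ matched to agent $i$ or to her blocks. If $i$ is matched to $j\in\G$, then $v_i(S_i)\ge v_{ij}$. Suppose she is matched to her outside option from round $t$. Write $z_1\ge z_2\ge\cdots$ for the entries of $a_{it}$, and let $q=1/\gamma_t$. She receives one item from each complete block of $B_{it}$. By Lemma~\ref{lem:auction}(i),
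\[
v_i(S_i)\ge\sum_{r\ge1}z_{rq}\ge\frac1q\sum_{r\ge q}z_r\ge\gamma_ta_{it}(B_{it})-z_1\ge\frac{\gamma_ty_{it}}4-\frac{\gamma_ty_{it}}8=g_{it}.
\]
In both cases, $w_i\log v_i(S_i)$ is at least the weight of her edge.
\end{proof}

Note that each agent's guarantee comes from a single item or from a subset of one answer of the $\Rel$ algorithm. We can output that set instead of $S_i$.

\section{The relocation problem}\label{sec:rel}

\subsection{From relocation to Nash social welfare}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Delete from the ground set of $v$ all items that are not affordable on their own. They remain available to the tenants. Let $U$ be the remaining ground set, $u=|U|$, and $F$ the optimum, which we may assume is positive. The best single item is a $u$-approximation, so we may assume $1\le\alpha<u$. We may also assume that the number $N$ of tenants is positive. Let $h=\lceil\log u\rceil$ and $H=hN$.

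Create a main agent with valuation $v$ and weight $H$. Each tenant $k$ becomes a unit-demand agent of weight 1. She values item $j$ at $2^{-\lceil H\ell_{kj}/B\rceil}$ if $\ell_{kj}\le B$, and at zero otherwise. These numbers have polynomial size.

An optimal relocation solution gives an allocation with weighted product at least $F^H2^{-H-N}$. Suppose the NSW algorithm gives the set $S$ to the main agent. The best items of the tenants form a matching that avoids $S$, so the weighted product of this allocation is at most $v(S)^H2^{-Hc(S)/B}$. The total weight is $H+N$. Taking $H$-th roots,
\[
v(S)\,2^{-c(S)/B}\ge\frac{F}{(2\alpha)^{1+1/h}}\ge\frac F{8\alpha}.
\]
By Lemma~\ref{lem:split}, $S\cap U$ splits into at most $2c(S)/B+1\le2\cdot2^{c(S)/B}$ affordable pieces. The best piece has value at least $F/(16\alpha)$.
\end{proof}

\subsection{Submodular valuations over $k$-systems}

A down-closed family $\I$ is a \emph{$k$-system} if, within any set, the sizes of any two maximal members of $\I$ differ by a factor of at most $k$. We adapt the greedy algorithm with a density threshold \cite{BV}. Marginal relocation costs can grow without bound as items are added, and the next lemma controls this.

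\begin{lemma}\label{lem:stages}
Let $c$ be a relocation cost, $T_s=\{t_1,\dots,t_s\}$ for $0\le s\le r$, and $T=T_r$. Suppose $c(T)$ and $c(O)$ are finite. Then each $o\in O\setminus T$ can be given a stage $s(o)\in\{0,\dots,r\}$, with each stage below $r$ used at most once, so that
\[
\sum_{o\in O\setminus T}c(o\mid T_{s(o)})\le c(O).
\]
\end{lemma}
\begin{proof}
We construct sets $Y_s$ with $T_s\subseteq Y_s\subseteq O\cup T_s$, starting with $Y_0=O$. If $t_s\in Y_{s-1}$, put $Y_s=Y_{s-1}$. Otherwise apply Lemma~\ref{lem:exchange}(b) to the blockers of $T_s$ and of $Y_{s-1}$, with $x$ the blocker of $t_s$. We obtain $Y_s$ from $Y_{s-1}$ by adding $t_s$ and removing at most one item $y\in Y_{s-1}\setminus T_s$. In all cases,
\[
c(Y_s)+c(y\mid T_{s-1})\le c(Y_{s-1})+c(t_s\mid T_{s-1}),
\]
where the term with $y$ is absent if nothing is removed. If $y\notin T$, give it stage $s-1$. Give stage $r$ to the items of $Y_r\setminus T$. Sum the inequalities over $s$, and use $c(Y_r)\ge c(T)+\sum_{o\in Y_r\setminus T}c(o\mid T)$, which holds by supermodularity.
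\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
The valuations in question are subadditive. By Theorem~\ref{thm:main}(i), it suffices to give a certified $(2k+6)$-approximation for $\Rel$ with one pair $(f,\I)$. For a list of pairs, we run it on each and keep the best answer. An additive clause is the case of additive $f$ and no constraint.

Delete the items that are not independent or not affordable on their own. Let $O\in\I$ be an optimal affordable set and $F=f(O)>0$. By trying the best singleton value times powers of two, we may assume we know $\theta\in(F/2,F]$. Put $\eta=\theta/(2B)$. Call $j$ \emph{dense} for $T$ if $f(j\mid T)\ge\eta\,c(j\mid T)$.

Start with $T=\emptyset$. Among the dense items $j\notin T$ with $T+j\in\I$, repeatedly add one with the largest $f(j\mid T)$. Stop when $c(T)>B$ or no such item exists. Let $T_s$ be the set after $s$ steps, and let $\delta_s$ be the gain in step $s$. An item that is dense for $T_s$ is dense for all earlier sets, since $f$ is submodular and $c$ is supermodular. Hence $\delta_1\ge\delta_2\ge\cdots$.

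If we stop with $c(T)>B$, then $f(T)\ge\eta\,c(T)>F/4$. Either the last item or the set of all earlier items has value at least $F/8$, and both are affordable.

Otherwise, take the stages from Lemma~\ref{lem:stages}. We bound $\sum_{o\in O\setminus T}f(o\mid T)$ in three parts.
\begin{itemize}
\item The items $o$ that are not dense for $T_{s(o)}$ contribute at most $\eta\,c(O)\le F/2$.
\item Suppose $o$ is dense for $T_{s(o)}$ and $T_{s(o)}+o\in\I$. Then $T_{s(o)}$ is not the final set, and $f(o\mid T)\le\delta_{s(o)+1}$. These stages are distinct, so such items contribute at most $f(T)$.
\item For each remaining $o$, let $e(o)$ be the first index $e$ with $T_e+o\notin\I$. Then $1\le e(o)\le s(o)$, so $o$ was a candidate in step $e(o)$ and $f(o\mid T)\le\delta_{e(o)}$. The items with $e(o)\le e$ form an independent set, and none of them can be added to $T_e$. So there are at most $ke$ of them. As the gains are nonincreasing, these items contribute at most $kf(T)$.
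\end{itemize}
Thus $F\le f(T)+F/2+f(T)+kf(T)$, that is, $f(T)\ge F/(2k+4)$. In either case, the marginal values of the returned items, taken in greedy order, form a certificate by submodularity.
\end{proof}

\subsection{A class for which weights are hard}

A \emph{subtree valuation} is given by a rooted tree with nonnegative integer edge lengths, a length bound written in unary, and a placement of items on vertices. The value of $S$ is the largest number of items of $S$ on a subtree that contains the root and obeys the bound. This is an XOS valuation.

We use the following theorem of Halperin and Krauthgamer \cite{HK}. For every $\varepsilon>0$, Group Steiner Tree on trees has no polynomial-time $\log^{2-\varepsilon}N$-approximation, where $N$ is the input size, unless NP has randomized quasi-polynomial time algorithms. Passing from this problem to budgeted coverage is a standard step; see \cite{CP}.

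\begin{proof}[Proof of Corollary~\ref{cor:hard}]
Dynamic programming on the tree finds, for every length and every count, the cheapest set of that many items on a rooted subtree of that length. This solves $\Knap$ exactly and answers value, demand and clause queries. So symmetric NSW has a constant-factor approximation, by \cite{DLRV} or Theorem~\ref{thm:sym}.

Consider a rooted Group Steiner Tree instance on a tree with $V$ vertices. Guess $\ell^*$ between the optimum and twice the optimum. Delete the edges longer than $\ell^*$, and round the other lengths up to multiples of $\ell^*/V$. Use $2V$ such units as the length bound. The optimal tree obeys this bound, and every subtree that obeys it has true length at most $2\ell^*$.

For each group, place one item on each of its vertices. If the group has $q$ items, add $q-1$ tenants who can occupy any of these items at cost zero and no other item. A set is then affordable exactly when it has at most one item of each group. The optimum of $\Rel$ is the number of groups.

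The unit-demand agents that the proof of Theorem~\ref{thm:main}(ii) creates here have values in $\{0,1\}$, so they are subtree valuations on stars. Hence an $\alpha$-approximation for asymmetric NSW over subtree valuations yields a subtree of length at most $2\ell^*$ that meets a $1/(16\alpha)$ fraction of the groups. Repeating this $O(\alpha\log N)$ times on the uncovered groups gives an $O(\alpha\log N)$-approximation for Group Steiner Tree. With $\alpha=\log^{1-\varepsilon}m$ this contradicts the theorem above, applied with $\varepsilon/2$.
\end{proof}

\section{The symmetric case}\label{sec:sym}

We prove Theorem~\ref{thm:sym} by reducing both allocation problems to $\Knap$, and then reducing $\Knap$ to either of them.

\subsection{Tools}

The first tool is Feige's oblivious rounding. His factor is $1/2$, and we state a weaker form.

\begin{theorem}[\cite{Fei}]\label{thm:feige}
Let $x_{i,S}\ge0$ be given explicitly, with $\sum_Sx_{i,S}\le1$ for every agent $i$ and $\sum_{i}\sum_{S\ni j}x_{i,S}\le1$ for every item $j$. A randomized polynomial-time procedure that does not access the valuations finds disjoint sets $A_i$ such that $\E\,v(A_i)\ge\frac13\sum_Sx_{i,S}v(S)$ for every $i$ and every subadditive valuation $v$.
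\end{theorem}

The second is a standard multiplicative weights bound \cite{AHK}.

\begin{lemma}\label{lem:mw}
Suppose that for any positive prices $p$ on a set $J$ we can find $z\in[0,n]^J$ with $\sum_jp_jz_j\le p(J)$. Then for any positive integer $N\ge3n\ln|J|$ we can generate $N$ such vectors whose average is at most 2 in every coordinate.
\end{lemma}
\begin{proof}
Start with unit prices and update $p_j\leftarrow p_j(1+z_j/n)$. The total price grows by a factor of at most $1+1/n$ per round. Let $\bar z$ be the average vector. Since $1+x\ge2^x$ on $[0,1]$, we get $2^{N\bar z_j/n}\le|J|e^{N/n}$. Hence $\bar z_j\le4/(3\ln2)<2$.
\end{proof}

The third is a lower tail bound. A bound of this kind is derived in \cite{DLRV} from a concentration inequality of Schechtman. We give a direct proof.

\begin{lemma}\label{lem:thin}
Let $v(\{j\})\le\nu$ for all $j\in A$, where $\nu>0$. Let $R$ contain each item of $A$ independently with probability $1/k$, for an integer $k\ge1$. Then
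\[
\E\log^+\frac{v(A)}{k\max\{v(R),\nu\}}\le4.
\]
\end{lemma}
\begin{proof}
Fix $\theta\ge\nu$ and $X\subseteq A$ with $v(X)\ge4k\theta$. We first show that $q:=\Pr[v(R\cap X)\ge\theta]\ge1/2$. Reveal $R\cap X$ item by item, and close a piece whenever its value reaches $\theta$. Every piece has value at most $2\theta$. Given the past, each further piece is closed with probability at most $q$. So if $q<1$, then $\E\,v(R\cap X)\le2\theta/(1-q)$. On the other hand, a uniformly random $k$-coloring of $X$ shows that $\E\,v(R\cap X)\ge v(X)/k\ge4\theta$. Thus $q\ge1/2$.

Now let $V=v(A)/(5k)$ and $\theta=V/2^r$ for an integer $r\ge0$, and suppose $\theta\ge\nu$. Scan $A$, and close a piece whenever its value reaches $4k\theta$. All pieces have value below $5k\theta$, so at least $2^r$ pieces are closed. By the first step and independence, $\Pr[v(R)<\theta]\le2^{-2^r}$. Therefore $\Pr[\max\{v(R),\nu\}<V/2^r]\le2^{-2^r}$ for all $r\ge 0$, since this event is empty if $V/2^r<\nu$. The expectation in the lemma is at most $\log5+\sum_{r\ge0}2^{-2^r}<4$.
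\end{proof}

\subsection{Symmetric NSW from a knapsack algorithm}

Assume $\opt>0$. Following \cite{GHV}, compute a matching $\tau:\A\to\G$ that maximizes $\prod_iv_{i\tau(i)}$. Let $H=\tau(\A)$, $J=\G\setminus H$ and $\nu_i=\max_{j\in J}v_{ij}$. If $J$ is empty, $\tau$ is optimal, so assume it is not. We need the rematching lemma of \cite{GHLVV}, which builds on \cite{GHV,LV}.

\begin{lemma}\label{lem:rematch}
Let $S_i\subseteq J$ be disjoint, and let $\pi$ be a partial matching from $\A$ to $H$. Put $X_i=\max\{v_i(S_i),v_{i\pi(i)},\nu_i\}$, where $v_{i\pi(i)}=0$ if $i$ is unmatched. Then some matching $\rho:\A\to H$ satisfies $\prod_iv_i(S_i+\rho(i))\ge\prod_iX_i$.
\end{lemma}
\begin{proof}
We may assume all $X_i>0$. Give each agent type $S$, $\pi$ or $\nu$ according to a term that attains $X_i$. From each agent $i_0$ of type $\nu$, form a sequence in which $i_{r+1}$ is the agent of type $\pi$ with $\pi(i_{r+1})=\tau(i_r)$, as long as there is one. Every agent has at most one predecessor and $i_0$ has none. So the sequences are finite and disjoint.

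In $\tau$, we could move $i_0$ to her best item of $J$ and move the rest of her sequence to their $\pi$-items. Since $\tau$ is optimal, $\prod_rv_{i_r\tau(i_r)}\ge\prod_rX_{i_r}$. Let $\rho$ agree with $\tau$ on the sequences and with $\pi$ on the other agents of type $\pi$. These items are distinct. Extend $\rho$ arbitrarily to the agents of type $S$.
\end{proof}

\emph{A fractional solution.} Apply Lemma~\ref{lem:mw} on $J$ with an even number $N$ of rounds. In each round, scale the prices to sum to $n$, and let every agent run the knapsack algorithm on $J$ with budget 1. Let $z_j$ be the number of answers that contain $j$. Let $t_i$ be the $(N/2)$-th largest value among the answers of agent $i$. Give weight $1/(2N)$ to each of her $N/2$ best answers. This defines a solution $x$ as in Theorem~\ref{thm:feige}, in which agent $i$ has total weight $1/4$ on sets of value at least $t_i$.

Let $(O_i)$ be optimal, and let $P_i$ be the average price of $O_i\cap J$ over the rounds. Then $\sum_iP_i\le n$. More than half of the rounds have an answer of value at most $t_i$. In one of them, the price of $O_i\cap J$ is at most $2P_i$. Lemma~\ref{lem:split} gives
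\begin{equation}\label{eq:symJ}
v_i(O_i\cap J)\le(4P_i+1)\,\alpha\max\{t_i,\nu_i\}.
\end{equation}

\emph{Rounding.} Apply Theorem~\ref{thm:feige} independently for $r=1,2,\dots$ to obtain allocations $(A_i^r)$. The valuation $\min\{v_i,t_i\}$ is subadditive, and its expectation on $A_i^r$ is at least $t_i/12$. So $v_i(A_i^r)\ge t_i/24$ with probability at least $1/24$. Let $r_i$ be the first trial in which this happens. Then $\E\,r_i\le24$, and $O(\log n)$ trials suffice for all agents with high probability.

Independently give each item of $J$ the color $r$ with probability $1/(r(r+1))$. Let $S_i$ consist of the items of $A_i^{r_i}$ that have color $r_i$. These sets are disjoint. Let $Z_i\ge1$ be minimal with $t_i\le Z_i\max\{v_i(S_i),\nu_i\}$. If $t_i=0$ then $Z_i=1$. Otherwise $\nu_i>0$, and Lemma~\ref{lem:thin} and Jensen's inequality give
\[
\E\log Z_i\le\log24+4+\E\log\big(r_i(r_i+1)\big)\le\log24+4+\log600<18.
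\]
By Markov's inequality, $(\prod_iZ_i)^{1/n}\le2^{36}$ with probability at least $1/2$.

\emph{Rematching.} Finally, assign $H$ by a matching $\rho$ that maximizes $\prod_iv_i(S_i+\rho(i))$. Let $h_i=|O_i\cap H|$, and let $\pi(i)$ be the best item of $O_i\cap H$ if there is one. With $X_i$ as in Lemma~\ref{lem:rematch}, inequality \eqref{eq:symJ} gives
\[
v_i(O_i)\le(h_i+4P_i+1)\,\alpha Z_iX_i.
\]
We have $\sum_i(h_i+4P_i+1)\le6n$. By the AM--GM inequality and Lemma~\ref{lem:rematch}, the allocation has NSW at least $\opt/(6\alpha(\prod_iZ_i)^{1/n})$. This is an $O(\alpha)$-approximation.

\subsection{Utilitarian welfare from a knapsack algorithm}

This direction is standard. Let $(O_i)$ now maximize utilitarian welfare, with value $\opt>0$. By also trying the best affordable single item, we may assume $\alpha\le m$. By trying powers of two, we may assume we know $\Gamma$ with $\opt/(8\alpha)<\Gamma\le\opt/(4\alpha)$.

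Apply Lemma~\ref{lem:mw} on $\G$, scaling the prices to sum to $\Gamma$. In each round, every agent runs the knapsack algorithm with the budgets $2^r\min_jp_j$, $r\ge 0$, up to $2\Gamma$. Among these answers and the empty set, she picks a set $T_i$ that maximizes $v_i(T_i)-p(T_i)$. If $O_i\neq\emptyset$, one of the budgets lies in $[p(O_i),2p(O_i))$. So
\[
v_i(T_i)-p(T_i)\ge\max\{0,\ v_i(O_i)/\alpha-2p(O_i)\},
\]
and hence $\sum_iv_i(T_i)\ge\opt/\alpha-2\Gamma\ge2\Gamma$.

Let $s\le1$ be the largest power of two with $s\sum_ip(T_i)\le\Gamma$. Then $s\sum_iv_i(T_i)\ge\Gamma/2$. This is clear if $s=1$, and otherwise it follows from $v_i(T_i)\ge p(T_i)$. Let $z_j$ be $s$ times the number of sets $T_i$ that contain $j$.

Averaging over the rounds and dividing by two gives a solution $x$ as in Theorem~\ref{thm:feige}, of value at least $\Gamma/4$. Its rounding has expected welfare at least $\opt/(96\alpha)$. After polynomially many repetitions we obtain an $O(\alpha)$-approximation.

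\subsection{A knapsack algorithm from either allocation problem}

Consider a $\Knap$ instance with budget 1. Delete the items of price above 1. Let $U$ be the remaining ground set and $u=|U|\ge2$. Let $O$ be an optimal set, of value $F>0$. Let $j^*$ be a most valuable single item, of value $\nu$.

\emph{Price classes.} Put $L=\lceil\log u\rceil$. Place $j\in U-j^*$ in the class $U_r$, where $r\in\{0,\dots,L\}$ is largest with $p_j\le2^{-r}$. Its rounded price $\hat p_j=2^{-r}$ satisfies $p_j\le\hat p_j\le2p_j+1/u$. Thus $\hat p(O-j^*)\le3$. Define
\[
b_r=\lfloor(L+1)\,\hat p(O\cap U_r)\rfloor+1.
\]
These are $L+1$ positive integers with sum at most $4(L+1)$. There are at most $2^{4(L+1)}\le(4u)^4$ such vectors, so we can try them all.

\emph{The instance.} Create $n=(L+1)u$ agents. For each $r$, create a pool of $s_r=3\cdot2^rb_ru$ items, each with nominal price $2^{-r}$. The pools have total nominal price at most $12n$. Moreover,
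\[
s_r\ge|U_r|\qquad\text{and}\qquad n\,|O\cap U_r|\le s_r/3.
\]
Every agent gets a copy of $v$. Her copy of $j^*$ is a new item that no other agent values. Her copy of $U_r$ is mapped into pool $r$ by a uniformly random injection, independently for all agents and classes.

\emph{A good allocation exists.} Order the agents. Give each agent her copy of $j^*$, and those items of her copy of $O$ that are not in the copy of $O$ of an earlier agent. Reveal the images of her items of $O\cap U_r$ one at a time. Each is uniform over at least $2s_r/3$ positions, and at most $s_r/3$ positions are taken by earlier agents. So she keeps each item with conditional probability at least $1/2$.

Her bundle therefore stochastically dominates an independent random half of $O$, and its value $Y_i$ is at least $\nu$. Lemma~\ref{lem:thin} gives $\E\log^+(F/(2Y_i))\le4$. By Markov's inequality, with probability at least $1/2$ the geometric mean of the $Y_i$ is at least $F/2^9$. Their arithmetic mean is then at least as large.

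\emph{Recovering a solution.} In this event, an $\alpha$-approximation for either objective returns bundles with $\sum_iv_i(S_i)\ge nF/(2^9\alpha)$. For NSW this uses the AM--GM inequality. Map the bundles back to subsets of $U$. Their total price is at most $12n+n$, where the second term accounts for the copies of $j^*$. By Lemma~\ref{lem:split}, they split into at most $27n$ pieces of price at most 1. By subadditivity, the best piece has value at least $F/(27\cdot2^9\alpha)$. A constant number of repetitions raises the success probability to $1/2$. This completes the proof of Theorem~\ref{thm:sym}.\qed

\section{Conclusions and future work}

To decide whether an XOS class admits a constant-factor approximation for Nash social welfare, it is enough to study one valuation: under a knapsack constraint if the weights are equal, and under a relocation constraint if they are arbitrary. The first statement holds for all subadditive classes.

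Two questions remain. First, Theorem~\ref{thm:main}(i) needs additive certificates, because the auction must know how much an agent loses when part of her bundle is taken. We do not know whether an uncertified algorithm for $\Rel$ suffices for general subadditive valuations. Second, our reductions lose large constant factors, so they say nothing about optimal constants. In particular, we leave open whether symmetric NSW with submodular valuations can be approximated within $e/(e-1)+\varepsilon$, as utilitarian welfare can \cite{Von}.

\end{document}
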